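# An asymptotic form of the Bourgain–Kontorovich theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(d)$ be the number of reduced fractions $b/d$ whose partial quotients lie in a finite alphabet of dimension $\delta>3/4$. We prove that $r(d)\sim c\,\varphi(d)d^{2\delta-2}$ for all but $O(N^{1-\eta})$ integers $d\le N$. For these $d$ we also determine how the numerators are distributed in intervals and in residue classes. The result covers the alphabet $\{1,2,3,4\}$, for which Kan proved the lower bound $r(d)\gg d^{2\delta-1.001}$ for almost all $d$.

**Keywords:** continued fraction, exponential sum, Zaremba's conjecture.

## 1. History of the problem

Fix a finite alphabet $\mathcal A\subset\mathbb N$. Let $\mathfrak R_{\mathcal A}$ consist of the continued fractions
$$[a_1,\dots,a_k]=1/(a_1+1/(a_2+\dots+1/a_k)),\qquad a_i\in\mathcal A .$$
Let $\mathfrak C$ be the corresponding set of infinite continued fractions, and $\delta$ its Hausdorff dimension. Put
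$$r(d)=\#\{b:\ \gcd(b,d)=1,\ b/d\in\mathfrak R_{\mathcal A}\},\qquad \mathfrak D_{\mathcal A}(N)=\{d\le N:\ r(d)>0\}.$$

**Conjecture 1.1** (Zaremba). For some alphabet $\{1,\dots,A\}$ one has $r(d)>0$ for all $d$.

An integer is *admissible* if, modulo every $q$, it is congruent to some $d$ with $r(d)>0$.

**Theorem 1.1** (Bourgain and Kontorovich [1]). If $\delta>307/312$, then $r(d)\gg N^{2\delta-1.001}$ for all admissible $d\in[N/2,N]$, apart from a proportion $O(e^{-c\sqrt{\log N}})$ of them.

Frolenkov and Kan [2] and Huang [3] lowered the threshold to $5/6$. Kan lowered it to $4/5$ in [4], to $11/14$ in [5] and to $(\sqrt{17}-1)/4$ in [6]. In [7] he obtained a positive proportion for $\delta>0.7748\ldots$ Magee, Oh and Winter [8] gave a power saving in the exceptional set for $\{1,\dots,5\}$. Recent preprints of Shkredov [9] and Zhang [10] establish Conjecture 1.1 with a large $A$, first for primes and then in general.

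These results bound $r(d)$ from below. The expected asymptotic formula for $r(d)$ was derived heuristically by Cohen [11].

## 2. Main results

Let $r(d;I,m,l)$ count the numerators $b$ above for which $b/d$ lies in the interval $I$ and $b\equiv l\pmod m$. Let $\rho(d;m,l)$ be the density of the integers $b\equiv l\pmod m$ that are coprime to $d$. Let $\nu$ be $\delta$-dimensional Hausdorff measure on $\mathfrak C$, normalized to have mass one.

**Theorem 2.1.** Let $\delta>3/4$. There are $c,\eta>0$, depending only on $\mathcal A$, such that
$$\sum_{d\le N}\ \max_{m\le N^\eta}\ \max_l\ \sup_I\ \bigl|r(d;I,m,l)-c\,\nu(I)\rho(d;m,l)\,d^{2\delta-1}\bigr|^2\ll N^{4\delta-1-\eta}. \tag{2.1}$$

**Theorem 2.2.** Let $\delta>3/4$. There are $\eta'>0$ and $k_0$ such that all but $O(N^{1-\eta'})$ integers $d\le N$ have the following properties.

1. $r(d)=c\,\varphi(d)d^{2\delta-2}\bigl(1+O(d^{-\eta'})\bigr)$.
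2. For every interval $I$, the proportion of the fractions $b/d\in\mathfrak R_{\mathcal A}$ that lie in $I$ is $\nu(I)+O(d^{-\eta'})$.
3. Some numerator $b$ has at most $k_0$ prime factors.

In particular $|\mathfrak D_{\mathcal A}(N)|=N+O(N^{1-\eta'})$, and every integer is admissible.

**Remark 2.1.** Theorem 2.2 contains both main theorems of [5]. It applies to $\{1,2,3,4\}$ and to $\{1,2,3,5\}$, whose dimensions are $0.7889\ldots$ and $0.7709\ldots$ [12]. Summation over $d$ identifies the constant as $c=2\delta\zeta(2)\lim N^{-2\delta}\sum_{d\le N}r(d)$.

**Remark 2.2.** One expects an asymptotic formula for almost all $d$, with suitable local factors, whenever $\delta>1/2$. We do not reach that range, and we do not compute $\eta$.

We use the circle method and the bilinear forms of [1]. As in [4], we obtain a saving from each end of a word. Lemma 4.2 is a recurrence estimate in the spirit of Eskin and Margulis [13]. On the major arcs we use congruence transfer operators, as in [8, 14]. We bound them by means of Selberg's $3/16$ theorem and the large dimension of representations, the latter in the tradition of Sarnak and Xue [15].

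## 3. Notation

Implied constants may depend on $\mathcal A$ and on an arbitrarily small $\varepsilon>0$. We write $e(x)=e^{2\pi ix}$. On $\mathbb R^2$, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to $\mathbb Z^2$.

A *word* is a finite, possibly empty, sequence $w=a_1\dots a_k$ of letters of $\mathcal A$. Its reversal is $w^*$. Put
$$g_a=\begin{pmatrix}0&1\\1&a\end{pmatrix},\qquad g_w=g_{a_1}\cdots g_{a_k},\qquad v(w)=g_w\binom01=\langle w\rangle\binom{[w]}{1}.$$
Thus $[w]$ is the continued fraction and $\langle w\rangle$ is its denominator. Distinct words have distinct matrices, and at most two words share a vector $v(w)$.

The matrices act on $[0,1]$ by fractional linear maps, with $|g_w'|=j_w^{-2}$, where $j_w(x)=\langle w\rangle(1+[w^*]x)$. We have
$$\langle w\rangle\langle w'\rangle\le\langle ww'\rangle=v(w^*)\cdot v(w')\le2\langle w\rangle\langle w'\rangle,\qquad |g_wx-[w]|\le\langle w\rangle^{-2}.$$

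Let $\Omega(X)$ be the set of words with $\langle w\rangle\ge X$ that have no shorter prefix with this property. For $X\ge1$ these words satisfy $\langle w\rangle\asymp X$.

Let $P_q$ be the set of $\xi\in(\mathbb Z/q)^2$ with $\gcd(\xi_1,\xi_2,q)=1$. Fix a smooth function $W\ge0$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

## 4. Basic properties of words

We use two standard facts [16, 17]. The first is
$$\#\{w:\langle w\rangle\le X\}\asymp X^{2\delta}\qquad(X\ge1). \tag{4.1}$$

The second concerns the operator $\psi\mapsto\sum_a j_a^{-2s}\,\psi\circ g_a$ on Lipschitz functions on $[0,1]$. For $s$ near $\delta$ it has a simple isolated leading eigenvalue $\Lambda(s)$, with $\Lambda(\delta)=1$ and $\Lambda'(\delta)<0$. At $s=\delta$ the eigenmeasure is $\nu$ and the eigenfunction $h$ is positive. We normalize it by $\int h\,d\nu=1$. In particular
$$\nu_y:=\nu(g_y\mathfrak C)=\int j_y^{-2\delta}d\nu\asymp\langle y\rangle^{-2\delta}.$$
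Also $\delta<1$, since $\mathcal A$ is finite.

**Lemma 4.1.** Consider a set of words with $\langle w\rangle\le X$ and $[w]$ in an interval $I$, any two of which satisfy $\det(v(w),v(w'))\equiv0\pmod q$. This set has $O\bigl(1+(X^2|I|/q)^\delta\bigr)$ elements.

*Proof.* First let $q=1$. We may assume $X^{-2}\le|I|\le1$. Put $Y=|I|^{-1/2}$. Fractions with denominators $O(Y)$ are $\gg Y^{-2}$ apart. So only $O(1)$ of our words have $\langle w\rangle<Y$, and the others have only $O(1)$ different prefixes in $\Omega(Y)$. Each prefix has $O((X/Y)^{2\delta})$ continuations, by (4.1).

For general $q$ put $Y=2X/\sqrt q$. Send each word to its prefix in $\Omega(Y)$, or to itself if $\langle w\rangle<Y$. If two words have the same image, removing their common prefix shows that $|\det(v(w),v(w'))|\le(X/Y)^2<q$. Hence $v(w)=v(w')$.

If $Y\le1$ there is only one image. Otherwise the images have denominators $O(Y)$ and lie within $Y^{-2}$ of $I$, and the case $q=1$ applies to them. ∎

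Let $\ell(L)$ be the length of a shortest nonzero vector of a lattice $L$. Put
$$L_q(w)=\{x\in\mathbb Z^2:\ \det(x,v(w))\equiv0\pmod q\}.$$
This lattice has index $q$ in $\mathbb Z^2$, and $L_q(w'w'')=g_{w'}L_q(w'')$.

**Lemma 4.2.** If $\delta>1/2$ and $V\gg\sqrt q$, then
$$\sum_{\langle w\rangle\asymp V}\frac{\sqrt q}{\ell(L_q(w))}\ll V^{2\delta}.$$

*Proof.* Let $L$ be a lattice of covolume $1$ with $\ell(L)\ge c_0$, where $0<c_0\le1$ is fixed. We claim that for $X\ge1$ and $0<\gamma\le c_0/2$,
$$\#\{w:\ X\le\langle w\rangle<2X,\ \ell(g_wL)\le\gamma\}\ll(\gamma X)^{2\delta}. \tag{4.2}$$

Let $x\in L$ be primitive with $|g_wx|\le\gamma$. Then $c_0\le|x|\le4\gamma X$. The second coordinate of $g_wx$ gives $|[w^*]x_1+x_2|\le\gamma/X$. It follows that $|x_1|\ge|x|/2$ and
$$\bigl|[w^*]+x_2/x_1\bigr|\le\frac{2\gamma}{X|x|}\ll|x|^{-2}.$$

Consider the vectors $x$ that occur with $|x|\asymp Y$. Each number $-x_2/x_1$ is within $O(Y^{-2})$ of $[p]$ for some word $p$ with $\langle p\rangle\ll Y$, namely a suitable prefix of $w^*$. For non-proportional vectors of $L$ these numbers are $\gg Y^{-2}$ apart. Hence there are $O(Y^{2\delta})$ such vectors.

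By Lemma 4.1, each of them serves $O((\gamma X/Y)^\delta)$ words. Summation over dyadic $Y\ll\gamma X$ proves (4.2). Since $2\delta>1$, summation over dyadic $\gamma$ and $X$ then gives
$$\sum_{\langle w\rangle\le X}\ell(g_wL)^{-1}\ll X^{2\delta}. \tag{4.3}$$

Now write each word in the lemma as $w'w''$ with $\langle w''\rangle\asymp\sqrt q$. There are $O(q^\delta)$ choices of $w''$. A vector of $L_q(w'')$ is either a multiple of $v(w'')$, or has determinant at least $q$ in absolute value with it. Hence $L=q^{-1/2}L_q(w'')$ satisfies $\ell(L)\gg1$. Apply (4.3) to the sum over $w'$, with $X\asymp V/\sqrt q$. ∎

**Lemma 4.3.** If $\delta>3/4$, the group $H$ generated by the $g_a$, $a\in\mathcal A$, is transitive on $P_q$ for every $q$.

*Proof.* Let $D$ be the greatest common divisor of the differences of the letters. By (4.1), the series $\sum_w\langle w\rangle^{-3/2}$ diverges. This excludes two cases.

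- Suppose $D\ge2$ and $1\notin\mathcal A$. Then $\sum_a a^{-3/2}\le2^{-3/2}\zeta(3/2)<1$, so the series converges.
- Suppose $D\ge4$ and $1\in\mathcal A$. Then $\sum_{a\ne1}a^{-3/2}\le\int_{1/2}^\infty(4x+1)^{-3/2}dx<0.29$. A run of $k\ge1$ ones has denominator at least $1.6^{k-1}$. So the sum of $\langle w\rangle^{-3/2}$ over all runs, including the empty one, is at most $3$. Since $3\cdot0.29<1$, the series again converges.

Therefore either $D=1$, or $D\in\{2,3\}$ and $1\in\mathcal A$.

Put $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. As $g_a^{-1}g_b=\tau^{b-a}$, in all remaining cases $H$ contains $\tau^D$ and $g_1$. Conjugating by $g_1$, we see that $H$ contains the maps
$$\xi\mapsto\xi+jD\det(\xi,z)\,z,\qquad j\in\mathbb Z,\quad z\in\{(1,0),(0,1),(1,1)\}.$$

We may assume $D^2\mid q$. Take $\xi\in P_q$. The powers of $g_1$ are transitive on $P_2$ and on $P_3$, so we can arrange $\xi\equiv(0,1)\pmod D$. A map with $z=(1,1)$ then gives $\xi_2\equiv1\pmod{D^2}$. Using the other two kinds of maps alternately, we make $\xi_2$ a unit, then $\xi_1=D$, then $\xi_2=1$, and finally $\xi_1=0$. ∎

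## 5. The basis of the proof

Let $\mathcal W$ be the set of nonempty words that do not end in two letters $a,1$ with $a+1\in\mathcal A$. The map $w\mapsto[w]$ is a bijection from $\mathcal W$ to $\mathfrak R_{\mathcal A}$.

Fix $m$, $l$ and a word $y$. Let $\mathcal W_y$ consist of the words of $\mathcal W$ that begin with $y$. Put
$$r_y(d)=\#\{w\in\mathcal W_y:\ \langle w\rangle=d,\ v(w)_1\equiv l\ (\mathrm{mod}\ m)\},\qquad S(\theta)=\sum_d r_y(d)W(d/N)e(d\theta).$$
We shall prove that for some $C,\eta_0>0$, uniformly in $y,m,l$,
$$\sum_{N\le d\le2N}\bigl|r_y(d)-c\,\nu_y\,\rho(d;m,l)d^{2\delta-1}\bigr|^2\ll m^CN^{4\delta-1-\eta_0}. \tag{5.1}$$

For $\gcd(a,q)=1$, let $\kappa(q)$ be the mean over $\xi\in P_{qm}$ of the function
$$1_{\xi_1\equiv l\,(m)}\,e(a\xi_2/q). \tag{5.2}$$
Write $c_q(d)$ for Ramanujan's sum.

**Lemma 5.1.** The number $\kappa(q)$ does not depend on $a$. Uniformly in $m$ and $l$,
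$$\mathfrak S_R(d):=\sum_{q\le R}\kappa(q)c_q(d)=\zeta(2)\rho(d;m,l)+O(d^\varepsilon/R).$$

*Proof.* By Möbius inversion, an additive character of exact order $n$ has mean $\mu(n)/|P_n|$ over primitive vectors. Here $|P_n|=n^2\prod_{p\mid n}(1-p^{-2})$. Expand the indicator in (5.2) into characters. The resulting orders are multiples of $q$ and do not depend on $a$. Hence $\kappa(q)$ is independent of $a$ and is $O(q^{-2})$.

Since $|c_q(d)|\le\gcd(q,d)$, the full series converges absolutely, and its tail is $O(d^\varepsilon/R)$. For $m\mid M$, orthogonality gives
$$\sum_{q\mid M}\kappa(q)c_q(d)=\frac M{|P_M|}\,\#\{\xi\in P_M:\ \xi_2=d,\ \xi_1\equiv l\ (\mathrm{mod}\ m)\}.$$
Along $M=k!$ the right side tends to $\zeta(2)\rho(d;m,l)$. ∎

## 6. The estimate on the minor arcs

Let $Q,K\ge1$ and $QK\le2\sqrt N$. Put
$$\mathfrak B=\{a/q+\beta \bmod 1:\ \gcd(a,q)=1,\ Q\le q<2Q,\ K\le1+N|\beta|<2K\},$$
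$$U=Q^{3/2}K,\qquad V=N/U,\qquad E=N^\varepsilon.$$
Then $V\ge Q^{1/2}K/4$ and $V\gg N^{1/4}$. In this section we assume only $\delta>1/2$.

**Lemma 6.1.** For every $\theta\in\mathfrak B$,
$$\sum_{\langle w\rangle,\langle w'\rangle\asymp V}\operatorname{meas}\{\theta'\in\mathfrak B:\ \|\theta v(w)-\theta'v(w')\|\le E/U\}\ll\frac{E^4V^{4\delta}}{N(QK)^\delta}.$$

*Proof.* Write $\theta=a/q+\beta$, $\theta'=a'/q'+\beta'$, $v=v(w)$ and $v'=v(w')$. The inequality provides $b\in\mathbb Z^2$ with
$$b\equiv a'v'\pmod{q'},\qquad|\theta v-b/q'-\beta'v'|\le E/U. \tag{6.1}$$

First fix $w$ and count the pairs $(b,q')$. Both $|\beta v|$ and $|\beta'v'|$ are $O(K/U)=O(Q^{-3/2})$. Therefore
$$x=q'av-qb$$
lies in $L_q(w)$ and has length $O(E\sqrt q)$. The vector $x$ determines $q'$ modulo $q$, hence $q'$ itself, and then $b$. So the number of pairs $(b,q')$ is
$$\ll E^2\bigl(1+\sqrt q/\ell(L_q(w))\bigr).$$
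By Lemma 4.2 there are $O(E^2V^{2\delta})$ triples $(w,b,q')$.

Now fix such a triple. By the congruence in (6.1), any two possible vectors $v'$ have determinant divisible by $q'$. The inequality in (6.1) confines $[w']$ to an interval of length $O(E/K)$. Indeed, this is trivial if $K\ll E$. Otherwise $|\beta'v_2'|\gg K/U$, while $\beta'v'$ is within $E/U$ of a fixed vector.

Lemma 4.1 now leaves $O(EV^{2\delta}(QK)^{-\delta})$ words $w'$. Given $w'$, the residue $a'$ is determined, and $\beta'$ lies in an interval of length $O(E/N)$. Multiplying the three bounds proves the lemma. ∎

**Theorem 6.1.** Uniformly in $y,m,l$,
$$\int_{\mathfrak B}|S(\theta)|^2d\theta\ll m^4N^{4\delta-1+\varepsilon}(QK)^{3-4\delta}.$$

*Proof.* Write each word counted by $S$ as $pw$ with $p\in\Omega(U)$. Then $\langle w\rangle\asymp V$. For large $N$, membership in $\mathcal W$ depends only on $w$.

If $\langle y\rangle<U$, beginning with $y$ is a condition on $p$. Otherwise it fixes $p$ and imposes a condition on $w$. Once $v(w)$ is fixed modulo $m$, the congruence is a condition on $p$. Thus $S$ is a sum of at most $m^2$ expressions
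$$S_1(\theta)=\sum_{p,w}\alpha_1(p)\alpha_2(w)W(\langle pw\rangle/N)\,e(\theta\langle pw\rangle),\qquad|\alpha_i|\le1.$$

Let $f\in L^2(\mathfrak B)$ have norm $1$. Apply Cauchy's inequality in $p$, and extend $u=v(p^*)$ to all of $\mathbb Z^2$ with a smooth, compactly supported majorant $\omega(u/U)\ge0$. This gives
$$\Bigl|\int_{\mathfrak B}fS_1\Bigr|^2\ll U^{2\delta}\sum_u\omega\Bigl(\frac uU\Bigr)\Bigl|\sum_w\alpha_2(w)W\Bigl(\frac{u\cdot v(w)}N\Bigr)\int_{\mathfrak B}f(\theta)e(\theta\,u\cdot v(w))\,d\theta\Bigr|^2.$$

Expand the square. The weight is a smooth function of $u/U$ with uniformly bounded derivatives. By Poisson summation, the sum over $u$ is $O(U^2)$, and it is $O(N^{-100})$ unless $\|\theta v(w)-\theta'v(w')\|\le E/U$.

We use $2|f(\theta)f(\theta')|\le|f(\theta)|^2+|f(\theta')|^2$, symmetry and Lemma 6.1. Taking the supremum over $f$, we obtain
$$\int_{\mathfrak B}|S_1|^2\ll\frac{E^4U^{2+2\delta}V^{4\delta}}{N(QK)^\delta}=E^4N^{4\delta-1}Q^{3-4\delta}K^{2-3\delta}.$$
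Finally $2-3\delta\le3-4\delta$, and $\varepsilon$ is arbitrary. ∎

## 7. The estimate on the major arcs

From now on $\delta>3/4$. In this section $\pi$ is an irreducible constituent, of dimension $n$, of the permutation representation of $GL_2(\mathbb Z)$ on some $\ell^2(P_q)$. We write $\|g\|$ for the largest absolute value of an entry of a matrix $g$.

**Lemma 7.1.** For unit vectors $f,f'$ in the space of $\pi$, and $X\ge1$,
$$\sum_{g\in GL_2(\mathbb Z),\ \|g\|\le X}|(\pi(g)f,f')|^2\ll X^2/n+X^{3/2}.$$

*Proof.* It suffices to sum over $SL_2(\mathbb Z)$. The other coset is treated by replacing $f$ with $\pi\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)f$.

Put $\Pi=\pi\otimes\bar\pi$, $\Phi=f\otimes\bar f$ and $\Phi'=f'\otimes\bar f'$. The summand equals $(\Pi(g)\Phi,\Phi')$. Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ is the projection onto the $SL_2(\mathbb Z)$-invariant vectors.

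Viewed as an operator, $\Phi_0$ is nonnegative, has trace $1$, and commutes with $\pi(SL_2(\mathbb Z))$. Its eigenspaces therefore have dimension at least $n/2$. Hence $(\Phi_0,\Phi')\le2/n$.

Let $B$ be the disc of radius $1$ about $i$ in the hyperbolic plane $\mathbb H$. Put $T=2\log X+4$ and
$$k(g)=\operatorname{meas}\{(z,z')\in B^2:\ \operatorname{dist}(z,gz')\le T\}.$$
Then $k(g)\gg1$ for $\|g\|\le X$, and $\sum_gk(g)\ll X^2$. We majorize our sum by inserting the weight $k$. The contribution of $\Phi_0$ is $O(X^2/n)$. The contribution of $\Phi_1$ is $\int_B(\mathcal KF(z),\Phi')\,dz$, where
$$F(z)=\sum_g1_B(g^{-1}z)\Pi(g)\Phi_1,\qquad\mathcal KF(z)=\int_{\operatorname{dist}(z,z')\le T}F(z')\,dz'.$$

We have $|F|\ll1$ and $F(gz)=\Pi(g)F(z)$. The mean of $F$ over $\Gamma(q)\backslash\mathbb H$ is an invariant vector orthogonal to all invariant vectors, so it is zero.

By Selberg's theorem [18], the Laplace spectrum on functions of mean zero on $\Gamma(q)\backslash\mathbb H$ lies in $[3/16,\infty)$. The corresponding spherical functions are $O(e^{-t/4})$ at distance $t$. So $\mathcal K$ has norm $O(e^{3T/4})=O(X^{3/2})$ on these functions. Since $|F|$ and $|\mathcal KF|$ are $SL_2(\mathbb Z)$-invariant,
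$$\int_B|\mathcal KF|^2\ll\int_{SL_2(\mathbb Z)\backslash\mathbb H}|\mathcal KF|^2\ll X^3\int_{SL_2(\mathbb Z)\backslash\mathbb H}|F|^2\ll X^3.$$
Cauchy's inequality completes the proof. ∎

Let $s=\sigma+it$. On Lipschitz functions from $[0,1]$ to the space of $\pi$, define
$$T_w\psi(x)=j_w(x)^{-2s}\pi(g_w)^{-1}\psi(g_wx),\qquad\mathcal L_s=\sum_{a\in\mathcal A}T_a.$$
Then $T_{ww'}=T_{w'}T_w$. For $\sigma>\delta$ the series
$$G_\pi(s)=\sum_wT_w=(1-\mathcal L_s)^{-1}$$
converges absolutely. Put $\eta_1=(\delta-3/4)/8$.

**Lemma 7.2.** If $n+|t|$ exceeds a constant depending on $\mathcal A$, then $G_\pi(s)$ continues holomorphically to $\delta-\eta_1<\sigma\le2$. Its norm there is $(n+|t|)^{O(1)}$.

*Proof.* Fix $t_0$, let $|t-t_0|\le1$, and put $X=n+|t_0|+1$. For large $X$, either $n\ge X/4$ or $|t|\ge X/4$. Put
$$\mathcal M=\sum_{w\in\Omega(X)}T_w,\qquad\|\psi\|_X=\|\psi\|_\infty+X^{-3/2}\operatorname{Lip}\psi.$$
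Every word is uniquely a string of words from $\Omega(X)$ followed by a word of denominator less than $X$. Hence
$$G_\pi(s)=\Bigl(\sum_{\langle w\rangle<X}T_w\Bigr)(1+\mathcal M)\sum_{k\ge0}\mathcal M^{2k}.$$
It is enough to prove $\|\mathcal M^2\|_X\le1/2$.

Let $\|\psi\|_X\le1$. The sum $\mathcal M^2\psi$ has $O(X^{4\delta})$ terms, each of weight at most $X^{-4\sigma}$. Differentiation gives $X^{-3/2}\operatorname{Lip}(\mathcal M^2\psi)\ll X^{4\eta_1-1/2}$.

To bound the values, replace $\psi(g_{ww'}x)$ by $\psi([w])$. The total error is again $O(X^{4\eta_1-1/2})$. Put $f_w=\pi(g_w)^{-1}\psi([w])$. For a unit vector $f'$, it remains to estimate
$$\Sigma=\sum_{w,w'\in\Omega(X)}j_w(g_{w'}x)^{-2s}j_{w'}(x)^{-2s}\,(f_w,\pi(g_{w'})f').$$

Suppose $n\ge X/4$. Cauchy's inequality and Lemma 7.1 give $\sum_{w'}|(f_w,\pi(g_{w'})f')|\ll X^{\delta+3/4}$ for each $w$. Therefore $\Sigma\ll X^{4\eta_1+3/4-\delta}$.

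Suppose $|t|\ge X/4$. Then $\Sigma\ll X^{-4\sigma}\sum_{w'}|F(g_{w'}x)|$, where
$$F(z)=\sum_w(X/\langle w\rangle)^{2s}(1+[w^*]z)^{-2s}f_w.$$
For $x_1,x_2,z\in[0,1]$, the phase $\log\frac{1+x_1z}{1+x_2z}$ has derivative $\frac{x_1-x_2}{(1+x_1z)(1+x_2z)}$. Integration by parts and Lemma 4.1 give
$$\int_0^1|F|^2\ll\sum_{w_1,w_2}\bigl(1+X|[w_1^*]-[w_2^*]|\bigr)^{-1}\ll X^{3\delta}.$$
In the same way $\int_0^1|F'|^2\ll X^{2+3\delta}$.

On an interval $J$ of length $\asymp1/X$ we have $\sup_J|F|^2\ll X\int_J|F|^2+X^{-1}\int_J|F'|^2$. By Lemma 4.1, $J$ contains $O(X^\delta)$ of the points $g_{w'}x$. Hence $\sum_{w'}|F(g_{w'}x)|^2\ll X^{1+4\delta}$, and so $\Sigma\ll X^{4\eta_1+1/2-\delta}$.

All the exponents obtained are negative. Thus $\|\mathcal M^2\|_X\le1/2$ for large $X$. ∎

**Lemma 7.3.** The operator $1-\mathcal L_{\delta+it}$ is invertible, unless $t=0$ and $\pi$ is trivial.

*Proof.* On the line $\sigma=\delta$ we have, with some $\vartheta<1$,
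$$\|\mathcal L_s^k\psi\|_\infty\ll\|\psi\|_\infty,\qquad\operatorname{Lip}(\mathcal L_s^k\psi)\ll\vartheta^k\operatorname{Lip}\psi+|s|\,\|\psi\|_\infty.$$
By the theorem of Ionescu Tulcea and Marinescu [19], the spectrum on the unit circle consists of eigenvalues. So suppose that $\mathcal L_s(h\phi)=h\phi$ with $\phi\ne0$.

This equation expresses $\phi(x)$ as a convex combination, with positive weights, of the vectors $j_a(x)^{-2it}\pi(g_a)^{-1}\phi(g_ax)$. Where $|\phi|$ is maximal, all these vectors equal $\phi(x)$. The set of maxima is thus closed and is mapped into itself by every $g_a$, so it contains $\mathfrak C$. Consequently
$$\phi(x)=j_w(x)^{-2it}\pi(g_w)^{-1}\phi(g_wx)\ne0\qquad(x\in\mathfrak C). \tag{7.1}$$

Suppose $t\ne0$. Let $\lambda_w$ be the larger eigenvalue of $g_w$, and take for $x$ the attracting fixed point of $g_w$. Then (7.1) shows that $\lambda_w^{2it}$ is an eigenvalue of $\pi(g_w)^{-1}$. As $\pi$ has finite image, all the numbers $\log\lambda_w$ lie in one discrete subgroup of $\mathbb R$.

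Take letters $a\ne b$. Let $\alpha,\alpha'$ be the diagonal entries of $g_b$ in an eigenbasis of $g_a$, so that
$$\operatorname{tr}(g_a^kg_b)=\alpha\lambda_a^k+\alpha'(-\lambda_a)^{-k},\qquad\alpha>0.$$
The ratio $\lambda_{a^kb}/\lambda_a^k$ tends to $\alpha$. By discreteness it equals $\alpha$ for large $k$. Comparing determinants gives $\alpha\alpha'=\det g_b$. Thus $g_b$ is triangular in this basis and shares an eigenvector with $g_a$. But $x^2+ax-1$ and $x^2+bx-1$ have no common root, a contradiction.

Suppose $t=0$. Then (7.1) gives $|\phi(x)-\phi(x')|=|\phi(g_wx)-\phi(g_wx')|$, which tends to zero as $w$ grows. So $\phi$ is constant on $\mathfrak C$, and its value is fixed by $H$. By Lemma 4.3 this value is a constant function on $P_q$. Hence $\pi$ is trivial. ∎

**Theorem 7.1.** There are $c_1,C_1,\eta_2>0$ with the following property. For every word $y$, every real $\beta$, and every $f:P_q\to\mathbb C$ with $|f|\le1$ and mean $\mathbb Ef$,
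$$\sum_{w\in\mathcal W_y}f(v(w))W\Bigl(\frac{\langle w\rangle}N\Bigr)e(\beta\langle w\rangle)=c_1\nu_y\,\mathbb Ef\int W\Bigl(\frac xN\Bigr)e(\beta x)x^{2\delta-1}dx+O\bigl((q+qN|\beta|)^{C_1}N^{2\delta-\eta_2}\bigr).$$

*Proof.* We first show that only finitely many $\pi$, up to isomorphism, have a given dimension $n$. Modulo $q$, the matrix $\tau$ is conjugate to $\tau^{j^2}$ for every $j$ coprime to $q$. So the set of eigenvalues of $\pi(\tau)$ is stable under $z\mapsto z^{j^2}$. This bounds the order $M$ of $\pi(\tau)$ in terms of $n$.

By Wohlfahrt's theorem [20], a congruence subgroup containing all conjugates of $\tau^M$ contains $\Gamma(M)$ up to sign. So $\ker\pi$ has bounded index, which proves the claim.

Lemma 7.2 therefore leaves only finitely many $\pi$ and a bounded range of $t$. These are covered by Lemma 7.3 and compactness. We obtain one $\eta_2>0$ such that every $G_\pi(s)$ continues to $\sigma\ge\delta-\eta_2$, with polynomial bounds in $n$ and $|t|$. The only singularity is a simple pole at $s=\delta$ for trivial $\pi$. Its residue is $\psi\mapsto h\int\psi\,d\nu/|\Lambda'(\delta)|$.

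Let $\mathcal Z$ be the set of two-letter words in $\mathcal W$, which is nonempty. Apart from $O(1)$ words, $\mathcal W_y$ consists of the words $ywz$ with $w$ arbitrary and $z\in\mathcal Z$. Regard $f$ as a constant function on $[0,1]$ with values in $\ell^2(P_q)$. Then
$$Z(s):=\sum_{w,z}\frac{f(v(ywz))}{\langle ywz\rangle^{2s}}=\sum_{z\in\mathcal Z}\langle z\rangle^{-2s}\Bigl(\sum_wT_wT_yf\Bigr)([z])\,(v(z)).$$

The Lipschitz norm of $T_yf$ is $O(q|s|)$, uniformly in $y$. Decompose $\ell^2(P_q)$ into irreducibles. It follows that $Z(s)$ continues to $\sigma\ge\delta-\eta_2$, with polynomial bounds in $q$ and $|t|$ away from $s=\delta$. Its residue at that point is $\tfrac12c_1\nu_y\,\mathbb Ef$, where
$$c_1=\frac2{|\Lambda'(\delta)|}\sum_{z\in\mathcal Z}\langle z\rangle^{-2\delta}h([z])>0.$$

For every $k$, the Mellin transform of $W(x/N)e(\beta x)$ at $2s$ is $O_k\bigl(N^{2\sigma}(1+N|\beta|)^k|s|^{-k}\bigr)$. Apply Mellin inversion and move the contour to $\sigma=\delta-\eta_2$. ∎

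## 8. Proof of Theorems 2.1 and 2.2

**Proof of (5.1).**Put $c=\zeta(2)c_1$ and $R=N^{\eta_3}$, where $0<\eta_3<1/10$ is small. Let $\mathfrak M$ be the set of points $a/q+\beta$ with $q\le R$ and $|\beta|\le R/N$. Define
$$S^*(\theta)=c_1\nu_y\sum_d\mathfrak S_R(d)d^{2\delta-1}W(d/N)e(d\theta)=c_1\nu_y\sum_{q\le R}\kappa(q)\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\mathcal J(\theta-a/q),$$
where $\mathcal J(\beta)=\sum_dd^{2\delta-1}W(d/N)e(d\beta)$.

Let $|\beta|\le1/2$. By Poisson summation, $\mathcal J(\beta)$ differs negligibly from the integral in Theorem 7.1, and it is $O_k(N^{2\delta}(1+N|\beta|)^{-k})$. So $S^*\ll1$ outside $\mathfrak M$, and on each arc of $\mathfrak M$ only its own fraction $a/q$ contributes appreciably.

Theorem 7.1, applied to the function (5.2) on $P_{qm}$, gives
$$S-S^*\ll(mR^2)^{C_1}N^{2\delta-\eta_2}\quad\text{on }\mathfrak M.$$
The measure of $\mathfrak M$ is $O(R^3/N)$.

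By Dirichlet's theorem, the complement of $\mathfrak M$ is covered by $O(\log^2N)$ sets $\mathfrak B$ with $R/2\le QK\le2\sqrt N$. Theorem 6.1 now yields
$$\int_0^1|S-S^*|^2\ll N^{4\delta-1}\bigl(R^3(mR^2)^{2C_1}N^{-2\eta_2}+m^4N^\varepsilon R^{3-4\delta}\bigr).$$
For small $\eta_3$ and still smaller $\varepsilon$, both terms save a power of $N$. Parseval's identity and Lemma 5.1 give (5.1). ∎

**Proof of Theorem 2.1.**

Let $1<Y<N$ and $N\le d\le2N$. A word of denominator $d$ has exactly one prefix $y\in\Omega(Y)$, and there are $O(Y^{2\delta})$ such words $y$.

Given $I$, only $O(1)$ of the intervals $g_y[0,1]$ meet both $I$ and its complement. Each of these has $\nu_y\ll Y^{-2\delta}$. Hence
$$\sup_I\bigl|r(d;I,m,l)-c\,\nu(I)\rho\,d^{2\delta-1}\bigr|\ll\sum_{y\in\Omega(Y)}\bigl|r_y(d)-c\,\nu_y\rho\,d^{2\delta-1}\bigr|+Y^{-2\delta}N^{2\delta-1},$$
where $\rho=\rho(d;m,l)$.

Take the maximum over $m\le Y$ and $l$, square, and sum over $N\le d\le2N$. By (5.1) the result is
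$$\ll N^{4\delta-1}\bigl(Y^{C+6}N^{-\eta_0}+Y^{-4\delta}\bigr).$$
Choose $Y=N^{\eta_0/(C+7)}$. This saves a power of $N$.

Apply this bound to each dyadic interval between $\sqrt N$ and $N$. The integers $d\le\sqrt N$ contribute $O(N^{3/2})$ trivially. For sufficiently small $\eta$ we obtain (2.1). ∎

**Proof of Theorem 2.2.**

It suffices to treat $d\in[N/2,N]$. By (2.1), for all but $O(N^{1-\eta/3})$ such $d$ we have
$$\bigl|r(d;I,m,l)-c\,\nu(I)\rho(d;m,l)d^{2\delta-1}\bigr|\le N^{2\delta-1-\eta/3} \tag{8.1}$$
simultaneously for all $I$, $l$ and $m\le N^\eta$. Since $\rho(d;1,0)=\varphi(d)/d\gg1/\log\log N$, properties 1 and 2 follow.

For squarefree $m$, the density $\rho(d;m,0)$ equals $\varphi(d)/(dm)$ if $\gcd(m,d)=1$, and is zero otherwise. Sifting the numerators is therefore a sieve problem of dimension at most one, uniformly in $d$.

By (8.1), the remainders for $m\le N^{\eta/6}$ total $O(N^{2\delta-1-\eta/6})$. The fundamental lemma of the sieve then produces a numerator with no prime factor below $N^{\eta/s_0}$, where $s_0$ is an absolute constant. As $b\le N$, this numerator has at most $s_0/\eta$ prime factors. This is property 3.

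Finally, a set of density one meets every residue class, so every integer is admissible. ∎
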